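\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbb E}}
\def\Ocal{{\mathcal O}}
\def\Acal{{\mathcal A}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Non-Archimedean H\'enon maps and strange attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Benedicks--Carleson theorem over every non-Archimedean local field of odd residue characteristic. In an explicit family of H\'enon maps, a set of parameters of positive Haar measure gives a non-hyperbolic attractor of non-integral dimension. This attractor is the support of a mixing SRB measure with a positive Lyapunov exponent, which describes the distribution of almost every orbit in the unit ball. The bounds on the Jacobian and on the measure of the parameter set are explicit. We also show that, as the Jacobian tends to zero, the proportion of maps in the family which are regular or stochastic tends to one.
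\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary of results}
Let $K$ be a non-Archimedean local field whose residue field has odd order $q$. Let $\Ocal$ be its ring of integers and $\pi$ a uniformizer, with $|\pi|=1/q$. Fix $Q\in\Ocal[x]$ whose reduction vanishes at every point of the residue field, to order two at one point and to order one at the others. The basic example is $Q(x)=x^{q+1}-x^2$. Then $P=Q/\pi$ maps $\Ocal$ into itself, and we consider the H\'enon maps
\begin{equation}\label{Henon}
\phi_{a,b}(x,y)=(a+by+P(x),\,x)\hskip1cm a\in\Ocal,\ \ 0<|b|<1.
\end{equation}
Each $\phi=\phi_{a,b}$ is an automorphism of $K^2$ which sends $\Ocal^2$ into itself, so it has the attractor
$$\Acal=\bigcap_{n\geq0}\phi^n(\Ocal^2).$$
Our goal is to show that $\Acal$ is often a strange attractor, in the sense that this term has for the real H\'enon map.

We call $\phi$ {\em stochastic} if there are an ergodic invariant probability measure $\mu$ and a number $\chi>0$ with the following properties.
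\begin{itemize}
\item For Haar-almost every $z\in\Ocal^2$, the forward orbit of $z$ is $\mu$-equidistributed and $\frac1n\log\|D\phi^n(z)\|\to\chi$.
\item The entropy of $\mu$ is $\chi$, and $\mu$ is an SRB measure: it is an average of measures which are absolutely continuous on unstable curves.
\end{itemize}
Here an unstable curve is an iterate of a Lipschitz graph over a disc which shrinks exponentially under backward iteration. It carries the Haar measure of that disc.

\begin{thm}\label{Main}
Let $|b|=q^{-\beta}$ with $\beta\geq100$. There is a compact set $G_b\subseteq\Ocal$, of Haar measure at least $(1-2/q)(1-1/q)^{100}$, such that the following hold for $\phi=\phi_{a,b}$ whenever $a\in G_b$.
\begin{itemize}
\item[{\bf (a)}] $\phi$ is stochastic, and its SRB measure $\mu$ is mixing.
\item[{\bf (b)}] The support of $\mu$ is $\Acal$. In particular $\phi$ is topologically mixing on $\Acal$.
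\item[{\bf (c)}] $\Acal$ is not hyperbolic. There are a point $z\in\Acal$ and a unit vector $v$ with $\|D\phi^n(z)v\|\leq q^{1-|n|}$ for all $n\in\ZZ$.
\item[{\bf (d)}] The Hausdorff dimension of $\Acal$ lies between $1+\frac{\log_q(q-1)}{1+\beta}$ and $1+\frac1{1+\beta}$.
\end{itemize}
\end{thm}

The measure of $G_b$ is at least $1-102/q$, so over a large residue field most parameters give a strange attractor.

Over the reals, the attractor observed by H\'enon \cite{He} was shown by Benedicks-Carleson \cite{BC} to exist for small Jacobians and a set of parameters of positive measure. Benedicks-Young \cite{BY} constructed its SRB measure, and Benedicks-Viana \cite{BV} proved that this measure governs almost every point of the basin. Other treatments are due to Wang-Young \cite{WY} and Berger \cite{BeY}. Theorem~\ref{Main} is a non-Archimedean counterpart of the three papers \cite{BC,BY,BV}.

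The search for such a counterpart was begun by Allen-DeMark-Petsche \cite{ADP}. They found quadratic H\'enon maps over ${\mathbb Q}_3$ with an infinite attractor and an equidistribution measure, and they noted that these maps are nonexpanding there and so not chaotic. Petsche \cite{Pe} then obtained chaotic attractors from the polynomial $Q(x)=x^q-x$, which Woodcock-Smart \cite{WS} had used in the area-preserving case. That polynomial has no critical point in $\Ocal$, and its attractors are uniformly hyperbolic and conjugate to a full shift, much like the solenoid. The difficulty of the real H\'enon attractor comes from its folds, to which orbits keep returning. As far as we know, no non-Archimedean plane automorphism was known to have a chaotic attractor with folds.

Our second result concerns the whole family. We call $\phi$ {\em regular} if there are a polydisc $U\subseteq\Ocal^2$ and an integer $j\geq1$ such that $\phi^j(U)\subseteq U$, the map $\phi^j$ is nonexpanding on $U$ for some norm, and almost every forward orbit in $\Ocal^2$ enters $U$. This is the kind of behavior found in \cite{ADP}.

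\begin{thm}\label{Dichotomy}
The set of $a\in\Ocal$ for which $\phi_{a,b}$ is regular or stochastic contains a Borel set whose Haar measure tends to $1$ as $b\to0$.
\end{thm}

The model for this statement is Lyubich's theorem on real quadratic polynomials \cite{Ly}; see also Avila-Moreira \cite{AM}. By analogy with Palis's conjecture \cite{Pa} one expects full measure for each small $b$, but we do not prove that. Note also that our maps have degree at least $q+1$, so we make no claim about the quadratic family of \cite{ADP}.

The proofs do not construct critical points. To each term of an orbit we attach a {\em depth}, which measures how nearly tangent the stable and unstable directions are there. We then argue by induction on depth rather than on time, discarding the parameters for which two deep terms can occur close together. This resembles the removal of double resonances in Anderson localization \cite{FSW}. From \cite{BC} we take the principle that for small $b$ only a few past histories can be told apart. As in Palis-Yoccoz \cite{PY}, we parametrize pieces of orbit by their two ends. The measure $\mu$ comes from a tower in the sense of Young \cite{Yo}, which we obtain by the renewal argument that Kesten \cite{Ke} used for self-avoiding walks. The use of area contraction to control the basin goes back to \cite{BV}.

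\subsection{Plan of the paper}
In \S\ref{Prelim} we fix notation. In \S\ref{General} we define depth and good parameters, and prove a stability result for pieces of orbit. In \S\ref{Exclusion} we estimate the measure of the good parameters. In \S\ref{SRB} we construct $\mu$, determine its basin, and prove Theorem~\ref{Main}. In \S\ref{RegSto} we prove Theorem~\ref{Dichotomy}.

\section{Non-Archimedean fields}\label{Prelim}

Let $\lambda$ be Haar measure with $\lambda(\Ocal)=1$, and let $\operatorname{ord}$ be the normalized valuation. The disc $x+\pi^k\Ocal$ has radius and measure $q^{-k}$. We use the maximum norm on $K^2$. A {\em similarity} of ratio $\theta$ is a map $g$ with $|g(x)-g(x')|=\theta|x-x'|$. Counting residue classes shows that a similarity takes a disc onto a disc and multiplies $\lambda$ by $\theta$. The Lebesgue density theorem holds for discs, by martingale convergence.

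Write $P[x,x']=(P(x)-P(x'))/(x-x')$, with $P[x,x]=P'(x)$. Since $Q$ has integral coefficients, on $\Ocal$ we have
\begin{equation}\label{DD}
|P[x,x']|\leq q,\hskip1cm |P[x,x']-P[y,y']|\leq q\max(|x-y|,|x'-y'|).
\end{equation}
The residue class of the double root is the {\em critical class}. As $q$ is odd, $Q''$ is a unit there, so $P'$ is a similarity of ratio $q$ from this class onto $\Ocal$. Let $c$ be its zero. Then $|P'(x)|=q|x-c|$ for all $x\in\Ocal$. Hence $|P(x)-P(c)|\leq q|x-c|^2$, and
\begin{equation}\label{Sim}
|x-c|=q^{-d}\ \Longrightarrow\ P\text{ is a similarity of ratio }q^{1-d}\text{ on }x+\pi^{d+1}\Ocal.
\end{equation}
From now on $|b|=q^{-\beta}$ with $\beta\geq100$.

\section{General properties of orbits}\label{General}

\subsection{Depth}
A {\em segment} for the parameter $a$ is a sequence $(x_n)$ in $\Ocal$, indexed by an interval of integers, which satisfies
$$x_{n+1}=a+P(x_n)+bx_{n-1}.$$
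The indices are called {\em sites}. An {\em orbit} is a segment indexed by $\ZZ$. By means of the pair $(x_1,x_0)$, orbits correspond to points of $\Acal$, and {\em forward segments} $(x_n)_{n\geq0}$ correspond to points of $\Ocal^2$. When comparing segments $x,x'$ for parameters $a,a'$ we write $\delta_n=|x_n-x'_n|$. Then
\begin{equation}\label{Forward}
\delta_{n+1}\leq\max(|a-a'|,\ q\delta_n,\ |b|\delta_{n-1}).
\end{equation}

Let $(V_n)$ be a sequence in $K$. A {\em test} for $V$ at the site $h$, of {\em range} $N\geq1$, is a sequence $(f_i)_{|i|\leq N}$ in $\Ocal$ with $f_0=1$ and
$$f_{\pm(i-1)}=V_{h\pm i}f_{\pm i}+bf_{\pm(i+1)}\hskip1cm(0<i<N).$$
Its {\em value} is $\tau=V_h+bf_{-1}+bf_1$. These equations say that
\begin{equation}\label{Psi}
\psi_{h-i}=f_{-i},\hskip1cm \psi_{h+i}=(-b)^if_i\hskip1cm(0\leq i\leq N)
\end{equation}
solves $\psi_{n+1}=V_n\psi_n+b\psi_{n-1}$ for $0<|n-h|<N$, and that $\tau=V_h\psi_h+b\psi_{h-1}-\psi_{h+1}$.

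\begin{lem}\label{Compare}
The values of two tests at $h$ of range at least $N$, for $V$ and $V'$ respectively, satisfy
$$|\tau-\tau'-V_h+V'_h|\leq\max\Big(|b|^N,\ \max_{0<|i|<N}|b|^{|i|}|V_{h+i}-V'_{h+i}|\Big).$$
\end{lem}
\begin{proof}
The elements $w_i=f_if'_{i+1}-f'_if_{i+1}$ of $\Ocal$ satisfy $w_0=f_1'-f_1$ and $w_{i-1}=(V_{h+i}-V'_{h+i})f_if'_i-bw_i$ for $0<i<N$. This bounds $b(f_1-f_1')$. The same argument bounds $b(f_{-1}-f'_{-1})$.
\end{proof}

A test for a segment $x$ means a test for $V_n=P'(x_n)$. A site $h$ of an orbit is {\em $k$-deep} if it has a test with $|\tau|\leq q^{1-k}$ and $|b|^N\leq q^{1-k}$. One may take $N$ minimal, so by compactness this is a closed condition on the orbit. The {\em depth} $d(h)\in\{0,1,\dots,\infty\}$ is the supremum of such $k$. Since $\tau\equiv P'(x_h)\pmod b$,
\begin{equation}\label{Shallow}
\text{for }k\leq\beta,\text{ the site }h\text{ is $k$-deep if and only if }x_h\in c+\pi^k\Ocal.
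\end{equation}
A {\em certificate of depth $d$} is a test with $|\tau|=q^{1-d}$ and $|b|^N\leq q^{-d}$. By Lemma~\ref{Compare}, all certificates at a given site of a segment have the same $d$, and in an orbit this $d$ is the depth.

\begin{lem}\label{Locate}
Let $x,x'$ be orbits for $a,a'$, and set $\eta=\max(|a-a'|,\sup_{i\geq1}|b|^i\delta_{h-i})$. Tests for $x$ and $x'$ at $h$ of range at least $N$ satisfy
$$|\tau-\tau'-P'(x_h)+P'(x'_h)|\leq\max(|b|^N,q\eta,\delta_h).$$
If $k\geq1$ and $h$ is $k$-deep for both orbits, then $\delta_h\leq\max(q^{-k},\eta)$.
\end{lem}
\begin{proof}
By (\ref{Forward}), $\delta_{h+i}\leq q^i\max(\delta_h,\eta)$ for $i\geq0$. The first claim now follows from (\ref{DD}) and Lemma~\ref{Compare}. In the second, $x_h$ and $x_h'$ are in the critical class, so $q\delta_h\leq\max(q^{1-k},q\eta,\delta_h)$.
\end{proof}

\subsection{Separation and records}\label{SepSect}
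This subsection is combinatorial, and applies to any function $d$ from an interval of integers to $\{0,1,\dots,\infty\}$. The {\em interior} of $(i,j)$ consists of the sites $i<n<j$. If their depths are finite, the {\em exponent} of $(i,j)$ is
$$e(i,j)=\sum_{i<n<j}(1-d(n)).$$
Fix a nondecreasing function $s$ with $s(0)=0$ and $s(k)\geq k$. The main example, for an integer $\kappa\geq1$, is
$$s_\kappa(k)=k\quad(k<\kappa),\hskip1cm s_\kappa(k)=\lfloor3k/2\rfloor\quad(k\geq\kappa).$$
We say $d$ is {\em $k$-separated} if $e(i,j)\geq s(k')$ whenever $1\leq k'\leq k$ and $i<j$ are consecutive among the sites of depth at least $k'$. A parameter $a$ is {\em $k$-good} if the depth function of every orbit for $a$ is $k$-separated. The words {\em separated} and {\em good} mean that these conditions hold for all $k$.

\begin{lem}\label{Sep}
Let $d$ be $k$-separated, and let the interior depths of $(i,j)$ be at most $k$.
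\begin{itemize}
\item[{\bf (a)}] If no interior site is deeper than both $i$ and $j$, then $e(i,j)\geq s(\min(k,d(i),d(j)))$.
\item[{\bf (b)}] In all cases $j-i\leq2+C_k(e(i,j)+k)$, where $C_k$ depends only on $k$ and $s$. If $s=s_\kappa$ then $C_k\leq2^\kappa(k+1)^2$.
\end{itemize}
\end{lem}
\begin{proof}
{\bf (a)} Let $k'=\min(k,d(i),d(j))$ and induct on $j-i$. If all interior depths are less than $k'$, this is the definition. Otherwise let $h$ be a deepest interior site, and say $d(h)\leq d(j)$. By induction $e(i,h)\geq s(k')$ and $e(h,j)\geq d(h)$. Now use $e(i,j)=e(i,h)+1-d(h)+e(h,j)$.

{\bf (b)} First assume the hypothesis of {\bf (a)}. Let $e^{(t)}$ be the exponent computed with $\min(d,t)$ in place of $d$. For $1\leq t\leq k$, let $N_t$ be the number of interior sites of depth at least $t$. These sites cut $(i,j)$ into $N_t+1$ intervals. At least $N_t$ of them have exponent at least $s(t)$, and the other has nonnegative exponent. Thus $e^{(t-1)}\geq N_t(s(t)+2-t)$, and
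$$e^{(t)}=e^{(t-1)}-N_t\geq e^{(t-1)}\Big(1-\frac1{s(t)+2-t}\Big).$$
The last factor is at least $1/2$, and is at least $(t+1)/(t+3)$ if $s(t)=\lfloor3t/2\rfloor$. Multiplying gives $j-i-1\leq C_ke(i,j)$. In general, cut $(i,j)$ at a deepest interior site and apply this to both parts.
\end{proof}

Suppose that $d$ is defined for $n\geq1$. As long as the depths before $n$ are finite, set $e_n=e(0,n)$ and $H(n)=e_n+d(n)+1$. Set $\rho_1=0$ and, for $n\geq2$,
$$\rho_n=\max_{0<h<n}\big(2d(h)-e(h,n)\big)=\max_{0<h<n}H(h)-e_n\geq0.$$
We call $n$ a {\em record} if $d(n)\geq\rho_n$; equivalently, if $H(n)$ exceeds all earlier values of $H$. The number $H(n)$ will be the number of digits of $x_1$ needed to determine the depth at $n$.

\begin{lem}\label{Records}
Let $d$ be separated and let $n$ be a record.
\begin{itemize}
\item[{\bf (a)}] $e(h,n)\geq d(h)$ for $0<h<n$.
\item[{\bf (b)}] If $d=d(n)$ is finite, there is a next record $n'\leq n+2+3dC_d$, and
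$$e_{n'}+\rho_{n'}=H(n)>e_n+\rho_n,\hskip8mm\rho_{n'}\leq d,\hskip8mm\rho_{n'}+s(\rho_{n'})\leq2d.$$
\end{itemize}
\end{lem}
\begin{proof}
{\bf (a)} If $d(h)\geq d(n)$, then $e(h,n)\geq2d(h)-\rho_n\geq d(h)$. Otherwise let $h'\leq n$ be the first site after $h$ with $d(h')\geq d(n)$. Lemma~\ref{Sep} gives $e(h,h')\geq d(h)$, and the first case gives $e(h,n)\geq e(h,h')$.

{\bf (b)} A site $h>n$ before the next record satisfies $H(h)\leq H(n)$, that is, $e(n,h)+d(h)<2d$. It has $d(h)<d$, since the first exception would have $e(n,h)\geq d$. It also has $e(n,h+1)\leq2d$. So Lemma~\ref{Sep} {\bf (b)} shows that $n'$ exists and bounds it. We have $\rho_{n'}=H(n)-e_{n'}=2d-e(n,n')$, and $e(n,n')\geq s(\min(d,\rho_{n'}))$ by Lemma~\ref{Sep} {\bf (a)}. This rules out $\rho_{n'}>d$ and gives the last inequality.
\end{proof}

\subsection{Words}
We now show that suitable pieces of orbit persist when their ends and the parameter are moved. An interval $(l,r)$ of an orbit $x$ is {\em admissible} if every interior site $h$ satisfies
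$$2d(h)\leq\beta(h-l)\hskip1cm\text{and}\hskip1cm d(h)\leq e(h,r).$$
It is {\em balanced} if the first inequality holds in the stronger form $d(h)\leq e(l,h)$. Its {\em level} $\rho$ is the maximum of $0$ and the numbers $2d(h)-e(h,r)$; this is at most the largest interior depth. Its {\em word} is the list of discs
$$D_n=x_n+\pi^{d(n)+1}\Ocal\quad(l<n<r),\hskip1cm D_r=x_r+\pi^\rho\Ocal.$$
A segment $y$ {\em follows} the word if $y_n\in D_n$ for $l<n\leq r$.

\begin{prop}\label{Word}
Let $a$ be $k$-good, and let $(l,r)$ be an admissible interval of an orbit for $a$, with exponent $e$ and interior depths at most $k$. For all $u\in\Ocal$, $w\in D_r$ and $\alpha\in a+\pi^{2k}\Ocal$, exactly one segment $(X_n(u,w,\alpha))_{l\leq n\leq r}$ for $\alpha$ follows the word and has $X_l=u$ and $X_r=w$. It has the following properties.
\begin{itemize}
\item[{\bf (a)}] In the variable $u$, each $X_n$ is $|b|^{(n-l)/2}$-Lipschitz, and is $|b|^{n-l}$-Lipschitz in the balanced case. Also $X_{r-1}$ is $|b|^{r-l-1}q^{-e}$-Lipschitz.
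\item[{\bf (b)}] In the variable $w$, each $X_n$ is $1$-Lipschitz, and $X_{l+1}$ is a similarity of ratio $q^{-e}$.
\item[{\bf (c)}] In the variable $\alpha$, each $X_n$ is $q^{k-1}$-Lipschitz. Also $X_{r-1}$ is $q^{-1}$-Lipschitz, and so is $X_{l+1}$ in the balanced case.
\item[{\bf (d)}] The segment has a certificate of depth $d(h)$ at each interior site $h$.
\end{itemize}
\end{prop}
\begin{proof}
We induct on $r-l$. If $r=l+1$ then $e=\rho=0$ and the segment is $(u,w)$. Otherwise let $h$ be a deepest interior site. Put $d=d(h)$, $e^-=e(l,h)$ and $e^+=e(h,r)$, so that $e=e^-+e^++1-d$ and $e^+\geq d$. By Lemma~\ref{Sep}, $(l,h)$ is admissible with $e^-\geq0$ and level at most $d$, and $(h,r)$ is balanced with level at most $\rho$. Let $X^-$ and $X^+$ be the segments attached to these intervals.

For $t\in D_h$, put $Y_n(t)=X^-_n(u,t,\alpha)$ if $n\leq h$, and $Y_n(t)=X_n^+(t,w,\alpha)$ if $n\geq h$. The segments we seek correspond exactly to the zeros in $D_h$ of
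\begin{equation}\label{Junction}
F(t)=\alpha+P(t)+bY_{h-1}(t)-Y_{h+1}(t).
\end{equation}
Since $F(x_h)=0$ when $(u,w,\alpha)=(x_l,x_r,a)$, we have in general
\begin{equation}\label{Fsmall}
|F(x_h)|\leq\max(|b|^{h-l},\ q^{-e^+-\rho},\ q^{-2k})\leq q^{-2d}.
\end{equation}

We claim that $F$ is a similarity of ratio $q^{1-d}$. Let $N=\min(h-l,r-h)$, so that $|b|^N\leq q^{-2d}$. For $t\neq t'$ put $\psi_n=(Y_n(t)-Y_n(t'))/(t-t')$. By {\bf (b)} for $X^-$ and {\bf (a)} for $X^+$, formula (\ref{Psi}) defines a test of range $N$ for $V_n=P[Y_n(t),Y_n(t')]$. Its value is the divided difference $F[t,t']$. Letting $t'\to t$ along a subsequence, we also get a test for $V_n=P'(Y_n(t))$.

To compare these tests we use
\begin{equation}\label{Near}
|b|^{|i|}\,|Y_{h+i}(t)-x_{h+i}|\leq q^{-d-1}\hskip1cm(|i|<N).
\end{equation}
This is clear for $i=0$. For $i\neq0$, change the variables one at a time. Changing $t$ or $\alpha$ moves every term by at most $q^{-d-1}$. Changing $u$ affects only $i<0$, and contributes at most $|b|^{(|i|+h-l)/2}\leq q^{-d-1}$ to the left side. Changing $w$ affects only $i>0$. It moves $Y_{h+1}$ by at most $q^{-2d}$, and hence moves $Y_{h+i}$ by at most $q^{i-1-2d}$, by (\ref{Forward}). This proves (\ref{Near}).

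By (\ref{DD}), (\ref{Near}) and Lemma~\ref{Compare}, the values of all these tests, for all $t,t',u,w,\alpha$, are congruent modulo $\pi^d$. One of them is the value $\tau$ of a test for $x$ itself. Since $h$ is $d$-deep, Lemma~\ref{Compare} gives $|\tau|\leq q^{1-d}$. Since $h$ is not $(d+1)$-deep, $|\tau|>q^{-d}$. So all the values have absolute value $q^{1-d}$. This proves the claim and supplies the certificate at $h$. By (\ref{Fsmall}), $F$ has a unique zero $Z(u,w,\alpha)$ in $D_h$.

When a variable changes, $Z$ moves by $q^{d-1}$ times the change in $F$ at the old zero. In $u$, therefore, $Z$ has Lipschitz constant $q^{d-1-e^-}|b|^{h-l}$. This is at most $|b|^{(h-l)/2}$, and at most $|b|^{h-l}$ in the balanced case, where $e^-\geq d$. In $w$, it is a similarity of ratio $q^{d-1-e^+}<1$. In $\alpha$, it is $q^{d-1}$-Lipschitz. Substituting $t=Z$ in $X^\pm$ gives {\bf (a)}, {\bf (b)} and the first part of {\bf (c)}. For the rest of {\bf (c)}, the motion of $Z$ contributes at most $q^{d-1-e^+}$ to the constant for $X_{r-1}$, and $q^{d-1-e^-}$ to the constant for $X_{l+1}$.
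\end{proof}

By {\bf (d)}, any orbit which follows the word has the same interior depths as $x$. When $\alpha=a$ we omit it from the notation.

A {\em leaf} over a disc $D$, starting at the site $l$, is the family of segments $(y_n)_{n\geq l}$ with $y_{l+1}=\xi\in D$ and $y_l=g(\xi)$, where $g:D\to\Ocal$ is $1$-Lipschitz. We identify the leaf with $D$. The lines $y_0=\text{const}$ are leaves over $\Ocal$.

\begin{cor}\label{Leaf}
In the setting of Proposition~\ref{Word}, take a leaf starting at $l$ over a disc containing $D_{l+1}$. Its segments which follow the word form a disc of radius $q^{-e-\rho}$. The map $\xi\mapsto y_r$ is a similarity of ratio $q^e$ from this disc onto $D_r$. From the site $r-1$ on, these segments form a leaf over $D_r$.
\end{cor}
\begin{proof}
For each $w\in D_r$, the contraction $\xi\mapsto X_{l+1}(g(\xi),w)$ has a unique fixed point $\xi(w)$. By {\bf (a)} and {\bf (b)}, $|\xi(w)-\xi(w')|=q^{-e}|w-w'|$, and $X_{r-1}(g(\xi(w)),w)$ is $1$-Lipschitz in $w$.
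\end{proof}

\begin{lem}\label{Exhaust}
Let $a$ be good. In any orbit, a finite run of sites of finite depth lies in the interior of a balanced interval. In particular, each site of finite depth has a certificate.
\end{lem}
\begin{proof}
Let $k$ exceed the depths in the run. Let $L$ and $R$ be the nearest $k$-deep sites to its left and right. If there is none on one side, choose that endpoint very far away. Among the subintervals of $(L,R)$ of greatest exponent, let $(l,r)$ be a shortest one. For an interior site $h$, $e(l,r)$ exceeds both $e(l,h)$ and $e(h,r)$, which says that $(l,r)$ is balanced.

If $l>L$, maximality gives $e(L,l)<d(l)<k$. By Lemma~\ref{Sep} this is impossible when $L$ is $k$-deep, and otherwise it bounds $l-L$ in terms of $k$. The same applies to $r$. So $(l,r)$ contains the run.
\end{proof}

\section{The abundance of good parameters}\label{Exclusion}

\subsection{One step of the exclusion}
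The next proposition shows that few parameters are lost in passing from one depth to the next.

\begin{prop}\label{Step}
Let $s=s_\kappa$ and $k\geq\max(68,4\kappa)$. Let $\Delta\subseteq\Ocal$ be a disc of radius $q^{-L}$, where $L=\lfloor15k/8\rfloor$. The parameters in $\Delta$ which are $(k-1)$-good but not $k$-good lie in finitely many discs of total measure at most $q^{-17k/200}\lambda(\Delta)$.
\end{prop}
\begin{proof}
For each such parameter $a$, choose an orbit $x$ with consecutive $k$-deep sites $0$ and $j>0$ such that $e=e(0,j)\leq3k/2-1$. We attach two words to it.

The {\em future word} is that of $(0,j)$. By Lemma~\ref{Sep} this interval is balanced, and $e\geq s(k-1)\geq k\geq4\kappa$. Its largest interior depth $d$ is at most $e/2$, since either $d<\kappa$ or $e\geq2s(d)+1-d\geq2d$. Each interior site has $e(h,j)\geq s(d(h))$, so the level satisfies $\rho\leq\max(\kappa,(d+1)/2)\leq e/4+1/2$. Hence
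\begin{equation}\label{Lbound}
e+\rho\leq L.
\end{equation}

For the {\em past word}, let $E=\lfloor k/50\rfloor\geq1$ and let $l<0$ be largest with $e(l,0)\geq E$. By Lemma~\ref{Sep}, $l$ exists and $(l,0)$ has no $k$-deep interior site. Moving $l$ one step left raises the exponent by at most $1$, so $e(l,0)=E$. For interior $h$ we have $d(h)\leq e(h,0)<E$, and so $e(l,h)=E-e(h,0)-1+d(h)\geq d(h)$. Thus $(l,0)$ is balanced, with level and interior depths less than $E$. Since $|l|\geq E+1$, we have $|b|^{|l|}\leq q^{-2k}$.

Proposition~\ref{Word} gives segments $X^-$ and $X^+$ for the past and future words, defined for all $\alpha\in\Delta$.

{\em At most $q^{2E-1}$ past words occur.} Fix $\alpha\in\Delta$. To a past word attach the disc $X^-_{l+1}(0,D_0,\alpha)$, whose radius is at least $q^{1-2E}$. If two of these discs meet, then after aligning left ends a single segment follows both words. By Proposition~\ref{Word} {\bf (d)}, the words agree at their common interior sites. In an admissible interval $e(l,h)<e(l,r)$ for interior $h$, so they have the same length and are equal. Thus the discs are disjoint, which gives the bound.

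{\em If $a$ and $a'$ have the same past word, then $\delta=|a-a'|\leq q^{1-2k}$.} Suppose not, and let $x,x'$ be their orbits. Apply Lemma~\ref{Locate} at the site $0$. Proposition~\ref{Word} gives $\eta\leq\max(|b|^{|l|},|b|\delta_0,q^E\delta)$, and $q^E\delta\leq q^{-k}$. Hence $\delta_0\leq q^{-k}$.

Using the words of $x$, define on $x_0+\pi^k\Ocal$ the function
$$F(t)=a+P(t)+bX^-_{-1}(x_l,t,a)-X^+_1(t,x_j,a).$$
As with (\ref{Junction}), $F[x_0,t]$ is the value of a test of range $\min(|l|,j)$, for a sequence $V$ with $|V_n-P'(x_n)|\leq q^{1-k}$. Since $0$ is $k$-deep, Lemma~\ref{Compare} gives $|F[x_0,t]|\leq q^{1-k}$. As $F(x_0)=0$, we get $|F(x_0')|\leq q^{1-2k}$.

Now $x_1'=a'+P(x_0')+bX^-_{-1}(x'_l,x'_0,a')$. By Proposition~\ref{Word} {\bf (a)} and {\bf (c)},
$$\big|x_1'-X_1^+(x_0',x_j,a')-(a'-a)\big|\leq\max(q^{1-2k},\delta/q)<\delta.$$
Thus $|x_1'-X_1^+(x_0',x_j,a')|=\delta$, which is at most $q^{-e-\rho}$ by (\ref{Lbound}). By Proposition~\ref{Word} {\bf (b)}, $x'$ follows the future word of $x$, and $\delta_j=q^e\delta$. In particular $x'$ has no $k$-deep site between $0$ and $j$. Exchanging $x$ and $x'$ shows that they have the same $j$.

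Finally apply Lemma~\ref{Locate} at the site $j$, where $\eta\leq\max(|b|^j,|b|\delta_j,q^{e/2}\delta)$. It gives $q^e\delta\leq\max(q^{-k},q^{e/2}\delta)$. This is false, because $e\geq k$ and $\delta>q^{1-2k}$.

So the parameters in question lie in at most $q^{2E-1}$ discs of radius $q^{1-2k}$. Their measure relative to $\Delta$ is at most $q^{2E-2k+L}\leq q^{k/25-k/8}=q^{-17k/200}$.
\end{proof}

\subsection{The set $G_b$}\label{Gb}
Small depths are handled with the one-variable map $P_a=a+P$ and its critical orbit $c_n=P_a^n(c)$. Take $s=s_1$. Let $M$ be the set of $a\in\Ocal$ for which $c_1,\dots,c_{100}$ and $P_a^2(c+\pi)$ all lie outside the critical class.

If $c_1,\dots,c_n$ are noncritical, then they stay in their residue classes as the parameter ranges over $a+\pi^n\Ocal$, and $c_{n+1}$ is a similarity from this disc onto $\Ocal$. This follows from (\ref{Sim}) by induction. For $n=1$ the same holds with $P_a^2(c+\pi)$ in place of $c_2$. So $M$ is a union of discs of radius $q^{-100}$, and $\lambda(M)\geq(1-2/q)(1-1/q)^{99}$.

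Every $a\in M$ is $67$-good. Indeed, let $k\leq67$, suppose that $a$ is $(k-1)$-good, and put $t=s(k)\leq\min(100,2k-1)$. If the site $0$ of an orbit is $k$-deep, then $|x_1-c_1|\leq q^{-t}$ by (\ref{Shallow}), and so $|x_n-c_n|\leq q^{n-1-t}$. Thus the sites $1,\dots,t$ have depth $0$. If $j$ is the next $k$-deep site, then $e(0,j)=t+e(t,j)\geq t$ by Lemma~\ref{Sep}.

Let $G_b$ be what remains of $M$ after removing the discs of Proposition~\ref{Step}, for all $k\geq68$ and all $\Delta\subseteq M$. It is compact and consists of good parameters. Since
$$\sum_{k\geq68}q^{-17k/200}\leq12q^{-5}<1/q,$$
its measure is at least $(1-2/q)(1-1/q)^{100}$.

\section{Good parameters: the SRB measure}\label{SRB}

\subsection{Assumptions and definitions}
Throughout \S\ref{SRB} we assume the following.
\begin{itemize}
\item $s=s_\kappa$, the parameter $a$ is good, and $\phi=\phi_{a,b}$.
\item $m\geq0$ is an integer with $\beta\geq3m+100$, and $B=c+\pi^m\Ocal$.
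\end{itemize}
For Theorem~\ref{Main} we will take $\kappa=1$ and $m=0$. By (\ref{Shallow}), each interior disc of a word is contained in $B$ or disjoint from it.

Fix a noncritical residue class $R$. The map $x\mapsto a+P(x)+bx-x$ is a similarity from $R$ onto $\Ocal$, so there is a constant orbit in $R$. Apply Proposition~\ref{Word} to its intervals $(l,1)$ and let $l\to-\infty$. We find that for each $w\in\Ocal$ there is exactly one orbit with $x_1=w$ and $x_n\in R$ for all $n\leq0$, and that these $x_n$ are $1$-Lipschitz in $w$. Let $\Omega$ be the set of these orbits. It is a leaf over $\Ocal$, and we regard it as a probability space under $\lambda$.

\subsection{Cells and returns}
If $n$ is a record of $x\in\Omega$, the {\em cell} of $x$ at $n$ is the disc $x_1+\pi^{e_n+\rho_n}\Ocal$ in $\Omega$.

\begin{lem}\label{Cells}
\begin{itemize}
\item[{\bf (a)}] All orbits $x'$ in the cell have the same depths before $n$, and $n$ is a record for each. The map $x_1'\mapsto x_n'$ is a similarity from the cell onto $x_n+\pi^{\rho_n}\Ocal$.
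\item[{\bf (b)}] The proportion of the cell on which $d(n)\geq k$ is at most $q^{\rho_n-k}$.
\end{itemize}
\end{lem}
\begin{proof}
By Lemma~\ref{Records} {\bf (a)}, $(l,n)$ is admissible of level $\rho_n$ for $l\ll0$. Apply Corollary~\ref{Leaf} to $(l,1)$ and to $(l,n)$, on the leaf of orbits which lie in $R$ at all sites up to $l$. It shows that the cell is the set of orbits in $\Omega$ which follow the word of $(l,n)$. This gives the claims about depths and about the similarity.

Let $n>1$. An orbit $x'$ in the cell has the same records as $x$ before $n$. If its next record came after $n$, its cell there would be the same disc, by Lemma~\ref{Records} {\bf (b)}. Then $x$ and $x'$ would have the same depth at $n$, a contradiction. This proves {\bf (a)}.

For two orbits of the cell, Lemma~\ref{Locate} applies at $n$ with $\eta\leq\max(|b|^{(n-l)/2},|b|\delta_n)$. Let $l\to-\infty$. If $n$ is $k$-deep for both we get $\delta_n\leq q^{-k}$, and {\bf (b)} follows.
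\end{proof}

Thus almost every orbit in $\Omega$ has infinitely many records $1=n_1<n_2<\cdots$. The cells at $n_i$, which we call the $i$-th cells, partition $\Omega$ up to a null set. Call a site $h>0$ {\em too deep} if $2d(h)>\beta h$.

\begin{lem}\label{TooDeep}
If $h$ is the first too deep site of $x\in\Omega$, then $h$ is a record, and $(0,h)$ is admissible with level and interior depths less than $h$. For given $h$, such $x$ have measure at most $|b|^{h/3}$.
\end{lem}
\begin{proof}
The sites $0<h'<h$ are less deep than $h$, so $d(h')\leq e(h',h)<h$ by Lemma~\ref{Sep}. Hence $(0,h)$ is admissible and $\rho_h<h<d(h)$. By Lemma~\ref{Cells}, the measure is at most $q^{h-\beta h/2}\leq|b|^{h/3}$.
\end{proof}

A {\em return} is a site $n\geq1$ with $\rho_n\leq m$ and $x_n\in B$. Every return is a record. Let $\sigma_j$ be the $j$-th return. We need the condition
\begin{equation}\label{Rec}
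\EE\,\sigma_j=O(j).
\end{equation}

\begin{lem}\label{Returns}
Condition (\ref{Rec}) holds in each of the following cases.
\begin{itemize}
\item[{\bf (a)}] $m$ equals a certain integer $m_0(\kappa)$, which does not depend on $a$ or $b$.
\item[{\bf (b)}] $\kappa=1$, $m=0$ and $a\in G_b$.
\end{itemize}
\end{lem}
\begin{proof}
Write $r_i=\rho_{n_i}$ and $d_i=d(n_i)$. Given the $i$-th cell, $d_i\geq r_i+t$ with probability at most $q^{-t}$. With $A=2^{\kappa+2}$, Lemma~\ref{Records} gives
$$n_{i+1}-n_i\leq A(d_i+1)^3,\hskip1cm r_{i+1}\leq\max\big(\kappa-1,\ (4d_i+1)/5\big).$$
So the conditional expectation of $n_{i+1}-n_i+10A(r_{i+1}^3-r_i^3)$ is at most $-3Ar_i^3+O(r_i^2+1)$, with a constant depending only on $\kappa$. It is therefore bounded above by some $A'$, and is negative once $r_i$ exceeds some $m_0=m_0(\kappa)$.

The $(i+1)$-st cell decides whether $n_i$ is a return. So the index of the record after $\sigma_j$ is a stopping time. Let $T$ be its minimum with an arbitrary large integer, and let $N_t$ be the expected number of $i<T$ with $r_i\leq t$. Summing the estimate above gives $\EE\,n_T\leq1+A'N_{m_0}$. By monotone convergence, it suffices to show that $N_{m_0}=O(j)$, uniformly in the truncation.

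{\bf (a)} If $r_i\leq m$, then $x_{n_i}$ is uniformly distributed on $c+\pi^{r_i}\Ocal\supseteq B$, given the $i$-th cell. So $n_i$ is a return with probability at least $q^{-m}$, and $N_m\leq q^mj$.

{\bf (b)} Here $N_0\leq j$. We claim that if $r_i\geq1$, then $r_{i+1}<r_i$ with conditional probability at least $1/q$. If $r_i\geq2$, this happens whenever $d_i=r_i$. If $r_i=1$, then $x_{n_i}\equiv c+\pi\pmod{\pi^2}$ with probability $1/q$. In that case the definition of $M$ shows that the depths at $n_i,n_i+1,n_i+2$ are $1,0,0$, and so $r_{i+1}=0$. The claim gives $N_t\leq N_0+q(N_{t-1}+1)$ for $t\geq1$, and hence $N_{m_0}=O(j)$.
\end{proof}

\subsection{Blocks and the construction of $\mu$}
Assume (\ref{Rec}) from now on. Take an admissible interval $(0,n+1)$ of an orbit, with $n\geq1$, level at most $m$, and $x_1,x_{n+1}\in B$. The list $W=(D_1,\dots,D_n)$ of its interior discs is a {\em block}, of length $|W|=n$ and exponent $e(W)=e(0,n+1)\geq1$. The conditions on its depths are
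\begin{equation}\label{Block}
2d(h)\leq\beta h,\hskip1cm e(h,n+1)\geq\max(d(h),\,2d(h)-m)\hskip1cm(1\leq h\leq n).
\end{equation}
A forward segment $y$ {\em carries} $W$ if $y_h\in D_h$ for $1\leq h\leq n$ and $y_{n+1}\in B$. By Corollary~\ref{Leaf}, on any leaf over $B$ the segments carrying $W$ form a disc of relative measure $q^{-e(W)}$. From the site $n$ on, they form another leaf over $B$.

It follows that the concatenation of two blocks is carried by an orbit in $\Omega$. It satisfies (\ref{Block}), so it is a block. Call a block {\em prime} if it is not such a concatenation. If a block can be cut into two blocks at each of two places, the part between them is also a block: it inherits the first condition of (\ref{Block}) from the left cut and the second from the right cut. Hence every block factors uniquely into primes.

\begin{lem}\label{Renewal}
The weights $\nu(W)=q^{-e(W)}$ form a probability measure on the primes, with finite mean length $\ell$. Let $S$ be the set of forward segments which carry infinitely many blocks. Then $S$ has the same relative measure $p>0$ in every leaf over $B$. Almost every segment of $S$ in such a leaf carries an infinite concatenation of primes, and under normalized Haar measure on $S$ these primes are independent with law $\nu$.
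\end{lem}
\begin{proof}
Let $u_n$ be the sum of $q^{-e(W)}$ over all blocks of length $n$. Condition $\Omega$ on $x_1\in B$. By Lemma~\ref{Records} {\bf (a)}, $u_n$ is the probability that $n+1$ is a return and none of $1,\dots,n$ is too deep. By Lemma~\ref{TooDeep}, some site is too deep with probability at most $2q^{m-\beta/3}\leq1/4$. By (\ref{Rec}) there is a constant $C$ such that $\sigma_{j+1}\leq Cj$ with probability at least $3/4$, for all $j\geq1$. Therefore
$$u_n\leq1\hskip1cm\text{and}\hskip1cm\sum_{n\leq Cj}u_n\geq j/2.$$

Let $f(z)=\sum\nu(W)z^{|W|}$, summed over the primes. Unique factorization gives $1+\sum u_nz^n=\sum_{i\geq0}f(z)^i$. For $0<z<1$ the left side is finite, and is at least a positive constant times $1/(1-z)$. So $0<1-f(z)=O(1-z)$, which gives $f(1)=1$ and $\ell=f'(1)<\infty$.

If one segment carries two blocks, then by Proposition~\ref{Word} {\bf (d)} every segment which carries the longer also carries the shorter. So the discs attached to blocks have the same measures, and the same pattern of inclusion and disjointness, on all leaves. Hence $p$ does not depend on the leaf, and $p\geq\limsup u_n>0$.

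For a prime $W$, the segments which carry $W$ and then continue with a member of $S$ form a subset of $S$ of relative measure $\nu(W)p$. These subsets are disjoint, since otherwise one prime could be cut at the end of another. As $\sum\nu(W)=1$, they exhaust $S$ up to a null set. Repeating this proves the last assertion.
\end{proof}

If $y$ and $y'$ carry the same infinite concatenation of primes, then
\begin{equation}\label{Stable}
|y_n-y_n'|\leq|b|^{n/2}\hskip1cm(n\geq0).
\end{equation}
Indeed, take the word of a long initial block, with right end $r$ and exponent $e$. The segment $X(y_0',y_r)$ is within $|b|^{n/2}$ of $y$ at the site $n$. It agrees with $y'$ at the site $0$ and is within $q^{-e}$ of it at the site $1$. So it tends to $y'$ termwise as the block grows.

By compactness and (\ref{Stable}), each bisequence $(W_j)_{j\in\ZZ}$ of primes is carried by a unique orbit, with $W_0$ beginning at the site $1$. Let $\mu_0$ be the image of $\nu^\ZZ$ in $\Acal$, and define
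$$\mu=\frac1\ell\sum_{i\geq0}\phi^i_*\big(\mu_0|_{\{|W_0|>i\}}\big),\hskip1cm\chi=\frac{\log q}{\ell}\sum_W\nu(W)e(W)>0.$$
The ends of the primes can be read from the orbit. They are the sites $n$ such that $x_{n+1}\in B$, the second condition of (\ref{Block}) holds for all $h\leq n$, and $2d(h)\leq\beta(h-n)$ for all $h>n$. So $(\phi,\mu)$ is isomorphic to the tower of height $|W_0|$ over the Bernoulli shift $\nu^\ZZ$. This tower is an irreducible stationary Markov chain. It is ergodic, and has entropy $\chi$ by Abramov's formula. When $m=0$ it is mixing, since a noncritical class is then a prime of length $1$.

Fix the past $(W_j)_{j<0}$. As with $\Omega$, the orbits which carry it form a leaf over $B$. By Corollary~\ref{Leaf} and the law of large numbers, this leaf is an unstable curve for almost every past. By Lemma~\ref{Renewal}, the conditional measure of $\mu_0$ on it is normalized Haar measure on $S$. Thus $\mu$ is an SRB measure.

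Call $z\in\Ocal^2$ {\em typical} if its forward orbit is $\mu$-equidistributed and $\frac1n\log\|D\phi^n(z)\|\to\chi$. For almost every sequence of primes, every segment carrying it is typical. Equidistribution follows from the ergodic theorem and (\ref{Stable}). For the exponent, Proposition~\ref{Word} {\bf (a)} and {\bf (b)} give $\|D\phi^{|W|}\|=q^{e(W)}$ at points which carry a block $W$. The law of large numbers then gives the limit along the ends of the primes. These ends are $o(n)$ apart and $D\phi^{\pm1}$ is bounded, so the full limit follows. In particular,
\begin{equation}\label{Typ}
\text{typical points have relative measure at least $p$ in every leaf over $B$.}
\end{equation}

\subsection{The basin of $\mu$}
Goodness is a condition on $\Acal$, which has measure zero. We now pass to the rest of $\Ocal^2$ by comparing its points with orbits in $\Omega$.

\begin{thm}\label{Basin}
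If (\ref{Rec}) holds, then almost every point of $\Ocal^2$ is typical. Hence $\phi$ is stochastic.
\end{thm}
\begin{proof}
Say that a forward segment $y$ {\em fails at $h$} if there is an $x\in\Omega$, with first too deep site $h$, such that $y$ follows the word of $x$ on $(0,h)$ and $y_h=x_h$.

Consider a cell at a record $n$, with no too deep site before $n$. Its orbits share a word on $(0,n)$. By Corollary~\ref{Leaf}, on each line $y_0=\text{const}$ the segments following this word form a disc with the same radius as the cell, and $y_n$ has the same distribution there as $x_n$ has on the cell. By Lemma~\ref{TooDeep} and Fubini's theorem,
\begin{equation}\label{Fail}
\text{the points of $\Ocal^2$ which fail at $h$ have measure at most $|b|^{h/3}$.}
\end{equation}

{\em Almost every $y$ which never fails is typical.} We first show that $y$ follows the words of a nested sequence of cells. Suppose it follows the word of a cell at $n$ as above; for $n=1$ this is trivial. Choose $x$ in the cell with $x_n=y_n$. Since $y$ does not fail, $n$ is not too deep for $x$. By Lemma~\ref{TooDeep}, neither is any site before the next record $n'$ of $x$.

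On the line through $y$, the segments which follow the word of $x$ on $(0,n')$ form a disc of radius $q^{-H(n)}$. They follow the old word and have $n$-th term in $x_n+\pi^{d(n)+1}\Ocal$. The segments with these two properties include $y$, and also form a disc of radius $q^{-H(n)}$. So the two discs coincide, and $y$ follows the new word.

Fix $i_0$. By (\ref{Rec}), the total measure of the $i$-th cells with no return among $n_{i_0},\dots,n_{i-1}$ tends to $0$ as $i\to\infty$. So for almost every $y$ which never fails, infinitely many of the records in its sequence are returns. At such a return $n$, consider the segments on the line which follow the same word on $(0,n)$ and have $n$-th term in $B$. They form a disc about $y$ of radius $q^{-e_n-m}$, and they continue as a leaf over $B$. By (\ref{Typ}), a proportion at least $p$ of this disc is typical. The radii tend to $0$, so $y$ is not a density point of the non-typical points on its line. The claim follows.

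{\em If $y$ fails at $h$, and its shift $(y_{h+i})_{i\geq0}$ fails at $n$, then $2n>\beta h$.} Let $x$ and $x'$ be the orbits which witness the two failures, and put $\tilde x_i=x_{h+i}$. Then $\tilde x_0=y_h$, and $|\tilde x_1-y_{h+1}|\leq|b|^h$ by Proposition~\ref{Word} {\bf (a)}.

Suppose that $|b|^h\leq q^{-2n}$. The exponent, level and interior depths of the word of $x'$ on $(0,n)$ are all less than $n$. By Proposition~\ref{Word} {\bf (b)}, $\tilde x$ follows this word, and $|\tilde x_n-x_n'|\leq q^{-n-1}$. The site $0$ of $\tilde x$ has depth greater than $\beta h/2\geq n$. So by Lemma~\ref{Sep} {\bf (a)}, the site $n$ of $\tilde x$ has depth $d<n$.

By Lemma~\ref{Exhaust}, $\tilde x$ has a certificate at $n$, with value $\tau$ of absolute value $q^{1-d}$. On the other hand $n$ is $(d+1)$-deep for $x'$. Lemma~\ref{Locate} applies to $\tilde x$ and $x'$ at $n$ with $\eta\leq\max(|b|^{n/2},|b|\delta_n)\leq q^{-n-1}$. It gives $|\tau|\leq q^{-d}$, a contradiction.

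{\em Almost every $y$ has a shift which never fails.} If every shift fails, restart at each failure. Each failure then takes more than $50$ times as long as the one before. So there are infinitely many pairs $(l,n)$ with $l\leq n/49$ such that the shift of $y$ by $l$ fails at $n$. Since $\phi^l$ multiplies Haar measure by $|b|^l$, (\ref{Fail}) shows that each of these events has measure at most $|b|^{n/3-l}$. The sum over all such pairs converges, and the Borel--Cantelli lemma applies.

Preimages of null sets are null, and a point with a typical iterate is typical. This completes the proof.
\end{proof}

\subsection{The strange attractor}
We can now prove the first main theorem.

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $G_b$ be as in \S\ref{Gb}, let $a\in G_b$, and take $\kappa=1$ and $m=0$.

{\bf (a)} Apply Lemma~\ref{Returns} {\bf (b)} and Theorem~\ref{Basin}. We saw that $\mu$ is mixing when $m=0$.

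{\bf (b)} Almost every $x\in\Omega$ has arbitrarily large returns $n$, and $e_n\to\infty$ along them. For $l\ll0$ the interval $(l,n)$ defines a block, so the orbits which follow its word have positive $\mu$-measure. By Proposition~\ref{Word} and (\ref{Forward}), these orbits are within $\max(|b|^{|l|/2},q^{-e_n})$ of $x$ at the sites $0$ and $1$. Hence the support of $\mu$ contains $\Omega$ and all its shifts.

Now let $x$ be any orbit. By separation it has at most one site of infinite depth, so after a shift all sites $n\leq1$ have finite depth. By Lemma~\ref{Exhaust} there are balanced intervals $(l,r)$ with $r>1$ and $l$ arbitrarily negative. By Corollary~\ref{Leaf}, some orbit $x'$ in a shift of $\Omega$ follows the same word and has $x_r'=x_r$. Then $\delta_0,\delta_1\leq|b|^{|l|}$. So $x$ is in the support.

{\bf (c)} Suppose that the site $1$ of $x\in\Omega$ has finite depth $d\geq1$, and let $\tau$ be the value of a certificate. Choose $x'\in\Omega$ with $x_1'$ critical and $P'(x_1')=P'(x_1)-\tau$. Then $\delta_1=q^{-d}$. If the site $1$ of $x'$ had depth $d'\leq d$, with certificate $\tau'$, then Lemma~\ref{Locate} with $\eta\leq|b|\delta_1$ would give $|\tau'|\leq q^{-d'}$, which is false. So $x'$ is deeper than $x$ at the site $1$.

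The nested closed subsets of $\Omega$ on which the site $1$ is $k$-deep are therefore nonempty, and some $x\in\Omega$ has $d(1)=\infty$. A limit of its tests is a test $(f_i)_{i\in\ZZ}$ of infinite range and value $0$. Then (\ref{Psi}) solves the linearized recurrence at every site, with $|\psi_{1+i}|\leq|b|^i$ for $i\geq0$. Since $|P'(x_n)|=q$ for $n\leq0$, the test equations give $\sup_{t\geq i}|f_{-t}|\leq q^{-1}\sup_{t\geq i-1}|f_{-t}|$ for $i\geq1$. Hence $|\psi_{1-i}|\leq q^{-i}$. Take $z=(x_2,x_1)$ and $v=(\psi_2,\psi_1)$.

{\bf (d)} Put $\theta=|b|/q$. The inverse $\phi^{-1}$ is $\theta^{-1}$-Lipschitz on $\Ocal^2$, so every ball of radius $\theta^n$ which meets $\Acal$ lies in $\phi^n(\Ocal^2)$. That set has measure $|b|^n$, so there are at most $|b|^n\theta^{-2n}=q^{(2+\beta)n}$ such balls. This gives the upper bound.

Each noncritical class is a block. So for each sequence $(R_n)_{n\leq0}$ of noncritical classes and each $w\in\Ocal$, there is one orbit with $x_n\in R_n$ for $n\leq0$ and $x_1=w$. Take two such orbits with the same $w$, whose classes first differ at the site $-j$. Solving the recurrence backward gives $\delta_{n-1}=\theta^{-1}\delta_n$ for $-j<n\leq0$, so $\delta_0=\theta^j$. If $w$ and the classes are chosen uniformly and independently, a ball of radius $\theta^j$ therefore has mass at most $\theta^j(q-1)^{-j}$. The mass distribution principle gives the lower bound.
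\end{proof}

\section{Small Jacobians: regular or stochastic}\label{RegSto}

\subsection{The critical orbit}
For small $b$, the alternative in Theorem~\ref{Dichotomy} is decided by the critical orbit $c_n=P_a^n(c)$. Put $d^*(n)=\operatorname{ord}(c_n-c)$, and define $e_n^*$, $H^*(n)$ and $\rho_n^*$ from $d^*$ as in \S\ref{SepSect}. Let $j_k$ be the least $n\geq1$ with $H^*(n)\geq2k$, and let $E_k=e^*_{j_k}$.

A {\em $k$-chain} is a sequence in $\Ocal$ with $|x_{n+1}-P_a(x_n)|\leq q^{1-2k}$. We give it the depth function $\operatorname{ord}(x_n-c)$. If $\beta\geq2k$, every segment is a $k$-chain.

\begin{lem}\label{Chain}
Let $k\geq1$, and suppose that $j_i$ exists and $E_i\geq s(i)$ for $1\leq i<k$.
\begin{itemize}
\item[{\bf (a)}] $j_k$ exists, and $d^*(h)\leq\min(e_h^*,k-1)$ for $0<h<j_k$.
\item[{\bf (b)}] A $k$-chain with $x_0\in c+\pi^k\Ocal$ has $|x_h-c_h|\leq q^{e_h^*+1-2k}$ for $0<h\leq j_k$. For $h<j_k$ this bound is at most $q^{-d^*(h)-1}$.
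\item[{\bf (c)}] If also $E_k\geq s(k)$, then every $k$-chain is $k$-separated.
\end{itemize}
\end{lem}
\begin{proof}
By induction every $k$-chain is $(k-1)$-separated. This includes $(c_n)_{n\geq0}$, for which $d^*(0)=\infty$.

{\bf (a)} Suppose that the bounds hold before $h$, and that $H^*(h)<2k$. Then $e_h^*+d^*(h)\leq2k-2$, while $e_h^*\geq\min(k-1,d^*(h))$ by Lemma~\ref{Sep} {\bf (a)}. Together these give the bounds at $h$. By Lemma~\ref{Sep} {\bf (b)} this cannot continue forever.

{\bf (b)} The second statement is the inequality $H^*(h)\leq2k-1$. The first holds for $h=1$. It passes from $h$ to $h+1$ by (\ref{Sim}), because $e^*_{h+1}\geq1$.

{\bf (c)} Let $0$ and $j$ be consecutive sites of depth at least $k$. By {\bf (a)} and {\bf (b)}, $j\geq j_k$ and $e(0,j_k)=E_k$. If $j>j_k$, then $e(j_k,j)\geq d(j_k)$ by Lemma~\ref{Sep} {\bf (a)}. So $e(0,j)\geq E_k$ in either case.
\end{proof}

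Apply the lemma with $s(k)=k$. Either there is a least $k$ with $E_k<k$, in which case we call $a$ {\em renormalizable}, or $E_k\geq k$ for all $k$. Let $M_\kappa$ be the set of $a$ such that $E_k\geq s_\kappa(k)$ for all $k$. These sets increase with $\kappa$.

\begin{lem}\label{AE}
Almost every non-renormalizable $a$ lies in some $M_\kappa$.
\end{lem}
\begin{proof}
For such $a$ we have $j_k>E_k\geq k$. So by Lemma~\ref{Chain}, $d^*(h)\leq e_h^*$ for all $h\geq1$, and $d^*$ is separated for $s(k)=k$. Let $n_1<n_2<\cdots$ be its records. Write $d_i=d^*(n_i)$, $r_i=\rho^*_{n_i}$ and $\xi_i=d_i-r_i$.

Let $n=n_i$, and let the parameter range over $a+\pi^{e_n^*+r_i}\Ocal$. By (\ref{Sim}) and induction on $h\leq n$, the map to $c_h$ is a similarity of ratio $q^{e_h^*}$. The change in the parameter itself is negligible at each step, because $e^*_{h+1}\geq1$. So the depths before $n$ are constant on this disc, and $c_n$ is uniformly distributed on $c+\pi^{r_i}\Ocal$. Thus $\xi_i\geq t$ with conditional probability $q^{-t}$.

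When a disc containing no non-renormalizable parameter is reached, continue the sequence with independent variables of the same law. The $\xi_i$ are then independent and geometric, with mean $1/(q-1)\leq1/2$. So for almost every non-renormalizable $a$,
$$U_i=\xi_1+\dots+\xi_i\leq(1/2+o(1))\,i\hskip1cm\text{and}\hskip1cm\xi_i=O(\log i).$$

By Lemma~\ref{Records}, $H^*(n_i)=U_i+i$ and $d_i\leq U_i$. Hence $d_i\leq(1/3+o(1))H^*(n_i)$. Each $j_k$ is a record with $H^*(j_k)\geq2k$, so $E_k\geq5k/4$ for large $k$.

The sequence $E_k$ is nondecreasing by Lemma~\ref{Records} {\bf (a)}. So Lemma~\ref{Chain} shows that $d^*$ is also separated for $s(k)=E_k$. Lemma~\ref{Records} {\bf (b)} now gives $r_{i+1}\leq8d_i/9+O(1)$, and so $d_i=O(\log i)=o(H^*(n_i))$. Therefore $E_k\geq(2-o(1))k$, which proves the lemma.
\end{proof}

\subsection{The dichotomy}
It remains to treat the renormalizable parameters and to combine the two cases.

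\begin{prop}\label{Regular}
Let $k$ be least with $E_k<k$, and let $j=j_k$. If $\beta\geq2\max(j,k)$, then $\phi_{a,b}$ is regular.
\end{prop}
\begin{proof}
Let $D=c+\pi^k\Ocal$ and $U=D\times\Ocal$. We have $d^*(j)\geq2k-1-E_k\geq k$. So Lemma~\ref{Chain} {\bf (b)} shows that $x_0\in D$ implies $x_j\in D$. That is, $\phi^j(U)\subseteq U$.

The difference of two points of $U$ is carried by $\phi^j$ to its image under the product of the matrices $\left(\begin{smallmatrix}V_h&b\\1&0\end{smallmatrix}\right)$, where $V_h=P[x_h,x_h']$ and $0\leq h<j$. By (\ref{Sim}) and Lemma~\ref{Chain} {\bf (b)}, $|V_0\cdots V_{j-1}|\leq q^{1-k+E_k}\leq1$. All entries of the product have absolute value at most $q^j$, and terms containing $b$ have absolute value at most $|b|q^j\leq q^{-j}$. So the upper left entry is bounded by $1$, and the second column by $q^{-j}$. Thus $\phi^j$ is nonexpanding on $U$ for the norm $\max(|x|,q^{-j}|y|)$.

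Let $y$ be a forward segment with $y_n\notin D$ for all $n\geq1$. Its depths $\operatorname{ord}(y_n-c)$ are less than $k$, so by Lemma~\ref{Chain} they are separated for $s(k)=k$. By Lemma~\ref{Records} there are infinitely many records $n$. Fix $y_0$ and let the next term range over $y_1+\pi^{e_n+\rho_n}\Ocal$. By (\ref{Sim}) and induction, $\delta_h=q^{e_h}\delta_1$ for $h\leq n$; the term $|b|\delta_{h-1}\leq|b|q^k\delta_h$ is negligible at each step. So this disc is mapped by a similarity onto $c+\pi^{\rho_n}\Ocal\supseteq D$, and a proportion at least $q^{-k}$ of it enters $U$. The radii tend to $0$. By the density theorem, the points which never enter $U$ form a null set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Dichotomy}]
The integers $j$ and $k$ in Proposition~\ref{Regular} are Borel functions of $a$. So the measure of the renormalizable parameters not covered by that proposition tends to $0$ as $\beta\to\infty$.

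Fix $\epsilon>0$. By Lemma~\ref{AE}, choose $\kappa$ such that $M_\kappa$ contains all non-renormalizable parameters outside a set of measure $\epsilon$. Take $s=s_\kappa$. By Lemma~\ref{Chain} and (\ref{Shallow}), every $a\in M_\kappa$ is $\lfloor\beta/2\rfloor$-good. For large $\beta$, Proposition~\ref{Step} shows that the parameters in $M_\kappa$ which are not good lie in an open set of measure at most
$$\sum_{k>\beta/2}q^{-17k/200},$$
and this tends to $0$. Once $\beta\geq3m_0(\kappa)+100$, every good parameter gives a stochastic map, by Lemma~\ref{Returns} {\bf (a)} and Theorem~\ref{Basin}. As $\epsilon$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
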